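\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\udim}{\overline{\dim}_B}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\title{Measures of full dimension for expanding toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an expanding integer matrix acting on $\T^d$. We prove that every compact invariant set carries an ergodic measure of full Hausdorff dimension if and only if either $A$ is totally irreducible, or each irreducible factor of its characteristic polynomial has roots of a single modulus. In the first case, the dimension of every ergodic measure and of every compact invariant set is an explicit function of its entropy. Outside these two cases, which happens first for $d=3$, some compact invariant set has dimension strictly larger than the supremum of the dimensions of its invariant measures. This solves a problem of Gatzouras and Peres for toral endomorphisms.
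\end{abstract}

\section{Introduction}
\subsection{Background and main results}
Let $A$ be a $d\times d$ integer matrix which is \emph{expanding}, meaning that all of its eigenvalues have modulus larger than $1$. It acts on $\T^d=\R^d/\Z^d$ by
$$T(x)=T_A(x)=Ax \bmod \Z^d .$$
A set $K$ is invariant if $TK\subseteq K$. The dimension $\dim\mu$ of a probability measure is the least Hausdorff dimension of a Borel set of full measure. A measure on $K$ has \emph{full dimension} if $\dim\mu=\dim_HK$.

When $d=1$, Furstenberg \cite{Fu} showed that the dimension of a compact invariant set is its topological entropy divided by $\log|A|$, so an ergodic measure of maximal entropy has full dimension. For the carpets of Bedford \cite{Be} and McMullen \cite{Mc} there is still an ergodic measure of full dimension, although it usually does not maximize entropy. In 1996 Kenyon and Peres \cite{KP} proved that such a measure exists on \emph{every} compact invariant set, provided that $T$ is a direct sum of conformal endomorphisms. This left open the case of a general matrix, which is the algebraic case of the following problem of Gatzouras and Peres.

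\begin{problem}[\cite{GP}]\label{prob}
Determine the expanding maps for which every non-empty compact invariant set carries an ergodic measure of full dimension.
\end{problem}

Das and Simmons \cite{DS} found a repeller in $\R^3$ with no such measure. Their construction needs branches with different derivatives, so it says nothing about toral endomorphisms. For these the difficulty lies elsewhere. The dimension of a measure depends on its projections along the fast eigendirections of $A$. In the setting of \cite{KP} these projections are factor maps onto smaller tori, while in general the directions are irrational and the projections have heavy overlaps.

To state our answer, let $0<\lambda_1<\dots<\lambda_s$ be the logarithms of the moduli of the eigenvalues of $A$, and let $d_1,\dots,d_s$ be their multiplicities. With the convention $1/\lambda_{s+1}=0$, put
$$\chi_i=\sum_{j\le i}d_j\lambda_j,\qquad c_i=\frac1{\lambda_i}-\frac1{\lambda_{i+1}},\qquad \varphi_A(h)=\sum_{i=1}^s c_i\min\{h,\chi_i\}.$$
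Thus $\varphi_A$ is the concave function given by the Kaplan--Yorke formula:
\begin{equation}\label{eq:phi}
\varphi_A(h)=d_1+\dots+d_{i-1}+\frac{h-\chi_{i-1}}{\lambda_i}\qquad\text{for }\chi_{i-1}\le h\le\chi_i .
\end{equation}
The matrix $A$ is \emph{totally irreducible} if every power of $A$ has a characteristic polynomial that is irreducible over $\mathbb Q$. Equivalently, the characteristic polynomial of $A$ is irreducible and no quotient of two distinct eigenvalues is a root of unity. We call $A$ \emph{split} if, for each irreducible factor of its characteristic polynomial, all the roots of that factor have the same modulus.

\begin{theorem}\label{main}
Let $A$ be an expanding integer matrix.
\begin{enumerate}
\item If $A$ is totally irreducible, then every ergodic measure $\mu$ and every non-empty compact invariant set $K$ satisfy
$$\dim\mu=\varphi_A(h(\mu)),\qquad \dim_HK=\dim_BK=\varphi_A(h_{\rm top}(K)).$$
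In particular, every ergodic measure of maximal entropy on $K$ has full dimension.
\item If $A$ is split, then every non-empty compact invariant set carries an ergodic measure of full dimension.
\item If $A$ is neither totally irreducible nor split, then there are compact invariant sets $K_0\subset K$ such that $\dim_HK_0<\dim_HK$ and every invariant probability measure on $K$ is supported on $K_0$.
\end{enumerate}
\end{theorem}

So the toral endomorphisms asked for in Problem \ref{prob} are exactly the totally irreducible ones and the split ones. This includes all expanding matrices when $d\le2$, and in no higher dimension. For instance,
\begin{equation}\label{eq:example}
A=\begin{pmatrix}2&1&0\\1&9&0\\0&0&2\end{pmatrix}
\end{equation}
has a compact invariant set of dimension at least $1.5$ whose invariant measures all have dimension at most $1.35$ (Example \ref{ex}).

Let us compare the three parts with earlier work. For $d=2$, part (1) follows from the theorem of Jordan and Rapaport \cite{JR} on ergodic measures on self-similar sets, which builds on Hochman \cite{Ho}. For Bernoulli measures and real eigenvalues it follows from Rapaport's theorem on diagonal self-affine measures \cite{Ra}. Part (1) allows any dimension, any ergodic measure and complex eigenvalues, and its proof uses no inverse theorem for entropy. A weaker inequality for the entropies involved was proved for irreducible automorphisms by Einsiedler and Lindenstrauss \cite{EL}. Kirat \cite{Ki} has announced measures of full dimension on self-affine sets with integer digits, which are invariant sets of a special kind. The recent projection theorems of \cite{BKK} concern typical tuples of matrices rather than powers of one matrix.

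Part (2) adds only Jordan blocks to \cite{KP}, and can also be derived from the weighted variational principle of Feng and Huang \cite{FH}. We give a short proof to complete the classification. Part (3) provides, to our knowledge, the first dimension gap for a toral endomorphism. The sets in part (3) do not have the specification property, and we do not decide what happens for those matrices under that extra assumption.

\subsection{Sketch of the proof of Theorem \ref{main}}
The argument has parallels with the work of Algom and Wu \cite{AW} on slices of carpets. They magnify a measure carried by a slice, record the symbolic state of the ambient set along the way, and split the limit into ergodic components. A component on which the slice has positive dimension forces a whole extra dimension transversal to the slice, while the other components force nothing. The components are then put back together using concavity of entropy along a geometric sequence of scales. Our slices are the intersections with the fast subspaces of $A$, and a variant of their concavity step is used for part (2).

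\begin{enumerate}
\item[(i)] For part (1) we prove the corresponding dichotomy: either the slices of an ergodic measure are points, or the projection along them has maximal entropy. Suppose that they are not points, and condition on the tail of the digit process. Once it has been magnified many times, the measure, blurred along the slices, is almost invariant under translations along them. So extending the blur from length $1$ to length $e^{O(N)}$ adds only $o(N)$ entropy. But such a long blur fills the torus at resolution $A^{-N}$, because the direction of the slices is Diophantine. Here triviality of the tail replaces Sinai's factor theorem, which is used in \cite{AW,Wu}.

\item[(ii)] For part (2) we magnify a Frostman measure on $K$, average over geometric scales, and use concavity. This device goes back to \cite{Mc,KP}.

\item[(iii)] For part (3) we exploit the fact that the dichotomy holds one component at a time. We build a set whose magnifications alternate, more and more slowly, between two ergodic components. One has more entropy than the slowest direction can hold, and the other has less. On the set itself the surplus of the first makes up for the shortage of the second, which no invariant measure can imitate.
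\end{enumerate}

\noindent\textbf{Organization.} Section \ref{sec:pre} collects the dimension and entropy tools. The three parts of Theorem \ref{main} are proved in Sections \ref{sec:one}, \ref{sec:two} and \ref{sec:three}.

\noindent\textbf{Notation.} We write $H$ for Shannon entropy and $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information. Integer parts of vectors are taken coordinatewise. The norm of a signed measure is its total variation.

\section{Preliminaries}\label{sec:pre}
\subsection{Lyapunov subspaces and a covering estimate}
Let $\R^d=E_1\oplus\dots\oplus E_s$ be the $A$-invariant decomposition in which the eigenvalues on $E_i$ have modulus $e^{\lambda_i}$. Write
$$U_i=E_1\oplus\dots\oplus E_i,\qquad W_i=E_{i+1}\oplus\dots\oplus E_s,$$
and let $\Pi_i$ be the projection onto $U_i$ along $W_i$. It commutes with $A$, and $|\det(A|_{U_i})|=e^{\chi_i}$.

\begin{lemma}\label{cover}
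Let $B$ be a ball, and suppose that for all large $N$ the set $Y\subset\R^d$ is covered by $e^{Nh+o(N)}$ translates of $A^{-N}B$. Then for every $i$,
$$\udim Y\le d_1+\dots+d_{i-1}+\frac{h-\chi_{i-1}}{\lambda_i}.$$
In particular, $\udim Y\le\varphi_A(h)$.
\end{lemma}
\begin{proof}
Since $\|A^{-N}|_{E_j}\|=e^{-N\lambda_j+o(N)}$, each translate is covered by $\exp\big(N\sum_{j<i}d_j(\lambda_i-\lambda_j)+o(N)\big)$ balls of radius $e^{-N\lambda_i}$. The last assertion follows from \eqref{eq:phi}.
\end{proof}

\subsection{Digit processes and the Ledrappier--Young formula}\label{sec:digits}
A \emph{digit process} is an ergodic shift-invariant probability measure $\PP$ on $D^{\Z}$, where $D\subset\Z^d$ is finite. We denote the coordinates by $a_k$, the shift by $\sigma$, and the $\sigma$-algebra generated by $(a_k)_{k\le0}$ by $\mathcal P$. Put
$$X=\sum_{k\ge1}A^{-k}a_k,\qquad h_i=I(a_1;\Pi_iX\mid\mathcal P),\qquad h_0=0.$$
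Note that $X\circ\sigma=AX-a_1$. We use the following version of the Ledrappier--Young formula \cite{LY}. It is Feng's theorem applied to the affine maps $y\mapsto A^{-1}(y+\Pi_ia)$, $a\in D$, of $U_i$.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{Fe}}]\label{LY}
For every $i$, the law of $\Pi_iX$ is exact dimensional, of dimension $\sum_{j\le i}(h_j-h_{j-1})/\lambda_j$. In particular, the law of $X$ has dimension $\sum_ic_ih_i$.
\end{theorem}

\begin{lemma}\label{upper}
For every $i$ we have $H(\lfloor A^N\Pi_iX\rfloor)\le Nh_i+o(N)$.
\end{lemma}
\begin{proof}
Given $u=(a_1,\dots,a_N)$, the vector $\lfloor A^N\Pi_iX\rfloor$ takes boundedly many values. Hence its entropy is at most
$$I(u;\Pi_iX)+O(1)\le I(u;\mathcal P)+I(u;\Pi_iX\mid\mathcal P)+O(1).$$
Here $I(u;\mathcal P)=H(u)-Nh(\PP)=o(N)$. Given $(a_l)_{l<k}$, the vectors $\Pi_iX$ and $\Pi_iX\circ\sigma^{k-1}$ determine each other. So the chain rule and stationarity give $I(u;\Pi_iX\mid\mathcal P)=Nh_i$.
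\end{proof}

We need two kinds of digit processes.
\begin{enumerate}
\item[(a)] Let $\mu$ be an ergodic measure for $T$, and identify $\T^d$ with $[0,1)^d$. The digits $a_k=\lfloor A\,T^{k-1}x\rfloor$ form a stationary sequence, which extends to a digit process. Then $X$ has law $\mu$ and determines $a_1$, so $h_s=h(\mu)$.
\item[(b)] Let the elements of $D$ be pairwise incongruent modulo $A\Z^d$, and let the digits be independent and uniform on $D$. The $|D|^N$ lattice points $\sum_{k\le N}A^{N-k}a_k$ are distinct, and $A^NX$ is within a bounded distance of the one that occurs. So $h_s\ge\log|D|$ by Lemma \ref{upper}.
\end{enumerate}

\subsection{Differential entropy}
If a random variable $Z$ in a torus or a Euclidean space has density $f$, let $\Ent(Z)=-\int f\log f$. The following facts are standard.

\begin{proposition}\label{ent}
\begin{enumerate}
\item If $Z,Z',V$ are independent and $Z+Z'$ has finite differential entropy, then
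$$0\le\Ent(Z+Z'+V)-\Ent(Z+Z')=I(Z+Z'+V;V)\le I(Z+V;V).$$
\item On $\T^d$ we have $\Ent(Z)\ge-\log\int f^2=-\log\sum_{m\in\Z^d}|\widehat f(m)|^2$.
\item On $\R^d$ we have $\Ent(Z\bmod\Z^d)\le\Ent(Z)$, and $\Ent(Z)$ is bounded above in terms of the variance of $Z$. If $Y$ is discrete, then $\Ent(Z)\le H(Y)+\Ent(Z\mid Y)$.
\end{enumerate}
\end{proposition}

\section{On the proof of Theorem \ref{main} part (1)}\label{sec:one}
In this section $A$ is totally irreducible. Everything rests on the following dichotomy.

\begin{theorem}\label{key}
For every digit process and every $1\le i\le s$, either $h_i=h_s$ or $h_i\ge\chi_i$.
\end{theorem}

Let us first deduce Theorem \ref{main} part (1). Let $\mu$ be ergodic, with digit process (a). By Theorems \ref{LY} and \ref{key},
$$\dim\mu=\sum_ic_ih_i\ge\sum_ic_i\min\{h(\mu),\chi_i\}=\varphi_A(h(\mu)).$$
For $\epsilon>0$, the Shannon--McMillan--Breiman theorem gives a set of positive measure that meets at most $e^{N(h(\mu)+\epsilon)}$ cylinders of length $N$ for all large $N$. Lemma \ref{cover} and exact dimensionality then give the opposite inequality.

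Now let $K$ be compact and invariant. A Bowen ball of order $N$ and small radius lies in a translate of $A^{-N}B$, for a fixed ball $B$. So $\udim K\le\varphi_A(h_{\rm top}(K))$ by Lemma \ref{cover}. As $T$ is expansive, $K$ carries an ergodic measure of maximal entropy, and we have just seen that its dimension is $\varphi_A(h_{\rm top}(K))$. This proves part (1).

\subsection{On the proof of Theorem \ref{key}}
Fix $i$, and let $\mathcal F$ be the $\sigma$-algebra generated by $\mathcal P$ and $\Pi_iX$. If $X$ is $\mathcal F$-measurable up to null sets, then $h_i=h_s$. We therefore assume that it is not, and prove that $h_i\ge\chi_i$.

\subsubsection{The direction of the slices}
Let $\mathcal A_j$ be the $\sigma$-algebra generated by $(a_k)_{k>j}$. By the theorem of Pinsker, Rokhlin and Sinai \cite{Pa}, the future tail $\bigcap_j\mathcal A_j$ and the past tail both agree with the Pinsker algebra, up to null sets. So the future tail defines an invertible ergodic factor, which is $\mathcal P$-measurable. We denote the points of this factor by $\xi$, its transformation again by $\sigma$, and its measure by $d\xi$. Write
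$$\PP=\int\PP_\xi\,d\xi,\qquad \sigma\PP_\xi=\PP_{\sigma\xi}.$$
For almost every $\xi$,
\begin{equation}\label{eq:tail}
\|\E_\xi(f\mid\mathcal A_j)-\E_\xi f\|_{L^1(\PP_\xi)}\longrightarrow0\qquad\text{for all }f\in L^1(\PP_\xi).
\end{equation}
Indeed, $\xi$ is $\mathcal A_j$-measurable, so $\E_\xi(f\mid\mathcal A_j)=\E(f\mid\mathcal A_j)$ almost surely. For indicators of cylinders \eqref{eq:tail} is thus the reverse martingale theorem, and the general case follows by density.

Let $\mathbb J$ be the law of a pair $(\omega,\omega')$ of samples from $\PP$ that are conditionally independent over $\mathcal F$. The two samples have the same $\xi$, and given $\xi$ each has law $\PP_\xi$. The vector
$$w=X(\omega')-X(\omega)$$
lies in $W_i$, and by assumption it is non-zero with positive probability. Let $\rho_\xi$ be its law given $\xi$, and let $S_\xi\subseteq W_i$ be the linear span of $\supp\rho_\xi$. The recurrence argument in the next lemma is that of Katok and Spatzier \cite{KS}.

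\begin{lemma}\label{direction}
For almost every $\xi$ we have $S_\xi\ne\{0\}$ and $S_{\sigma\xi}=AS_\xi$, and $\supp\rho_\xi$ generates a dense subgroup of $S_\xi$.
\end{lemma}
\begin{proof}
The algebra $\sigma^{-1}\mathcal F$ is generated by $\mathcal F$ and $a_1$. Let $\mathbb J'$ be the conditionally independent coupling over it. Then $\mathbb J'\ll\mathbb J$, with density $1_{\{a_1=a_1'\}}/\PP(a_1\mid\mathcal F)$. Moreover $(\sigma\times\sigma)\mathbb J'=\mathbb J$, and $w\circ(\sigma\times\sigma)=Aw$ holds $\mathbb J'$-almost surely. Hence $\rho_{\sigma\xi}\ll A\rho_\xi$, and so $S_{\sigma\xi}\subseteq AS_\xi$. By invariance and ergodicity, $\dim S_\xi$ is almost surely constant. This constant is positive, and the inclusion is an equality.

Let $G_\xi$ be the closed group generated by $\supp\rho_\xi$. It spans $S_\xi$, so
$$r(\xi)=\sup_{v\in S_\xi}\operatorname{dist}(v,G_\xi)<\infty .$$
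Since $A^{-j}G_{\sigma^j\xi}\subseteq G_\xi$ and $A^{-j}S_{\sigma^j\xi}=S_\xi$, we have $r(\xi)\le\|A^{-j}\|\,r(\sigma^j\xi)$. Poincar\'e recurrence gives $r(\xi)=0$.
\end{proof}

\subsubsection{A Diophantine estimate}
The subspace $S_\xi$ need not be constant, because it may rotate inside a complex eigenspace. The next lemma is the only place where total irreducibility is used.

\begin{lemma}\label{dioph}
There is $\beta=\beta(A)>0$ such that, for almost every $\xi$, some unit vector $v\in S_\xi$ and some $c>0$ satisfy
\begin{equation}\label{eq:dioph}
|\langle m,v\rangle|\ge c|m|^{-\beta}\qquad\text{for all }m\in\Z^d\setminus\{0\}.
\end{equation}
\end{lemma}
\begin{proof}
The eigenvalues of $A$ are simple. Write $A=A_+A_0$, where $A_+$ is multiplication by $e^{\lambda_j}$ on $E_j$. Then $A_0$ commutes with $A_+$, and the closed group $G$ that it generates is a compact abelian Lie group.

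Call a subspace $S$ \emph{graded} if $S=\bigoplus_j(S\cap E_j)$. The graded subspaces are the fixed points of $A_+$ in the Grassmannian, and they form a closed $G$-invariant set. For any $S$, the sequence $A_+^nS$ converges to a graded subspace, as one sees by taking a basis of $S$ adapted to the flag $(U_j)$. So $A^nS$ approaches the set of graded subspaces. The law of $S_\xi$ is $A$-invariant, so by Poincar\'e recurrence $S_\xi$ is almost surely graded. Its law is then invariant under $A_0$, and hence under $G$. By Fubini's theorem it is enough to fix $0\ne v\in E_j$ and prove \eqref{eq:dioph} for $gv$, for Haar-almost every $g\in G$.

Choose eigenvectors $\mathbf e_\alpha\in\Z[\alpha]^d$, one for each eigenvalue $\alpha$, that are Galois conjugates of each other. They form a basis of $\mathbb C^d$. So for $m\ne0$ the conjugate algebraic integers $\langle m,\mathbf e_\alpha\rangle$ are non-zero, where the pairing is bilinear. Their product is a non-zero integer, and therefore
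\begin{equation}\label{eq:liouville}
|\langle m,\mathbf e_\alpha\rangle|\ge c_A|m|^{1-d}.
\end{equation}

We have $g\mathbf e_\alpha=\psi_\alpha(g)\mathbf e_\alpha$ for a character $\psi_\alpha$ of $G$. If $\alpha\ne\alpha'$ have the same modulus, then $(\psi_\alpha/\psi_{\alpha'})(A_0)=\alpha/\alpha'$ is not a root of unity. So $\psi_\alpha\ne\psi_{\alpha'}$ on the identity component of $G$, which is a torus. Hence there is a homomorphism $\theta$ from the unit circle to $G$ with $\psi_\alpha(\theta(z))=z^{n_\alpha}$, where $n_\alpha\ne n_{\alpha'}$ for all such pairs. Fix $q\ge1$ with $|n_\alpha-n_{\alpha'}|\le q$ for all $\alpha,\alpha'$.

Write $v=\sum v_\alpha\mathbf e_\alpha$, the sum being over $|\alpha|=e^{\lambda_j}$. For every $g\in G$,
$$\langle m,\theta(z)gv\rangle=\sum v_\alpha\psi_\alpha(g)\langle m,\mathbf e_\alpha\rangle z^{n_\alpha}.$$
Up to a power of $z$, this is a polynomial of degree at most $q$. By \eqref{eq:liouville} it has a coefficient of modulus at least $c_v|m|^{1-d}$. Factoring into linear terms shows that a polynomial of degree at most $q$, with a coefficient of modulus $b$, is smaller than $\epsilon b$ on a subset of the circle of measure $O_q(\epsilon^{1/q})$. Take $\epsilon=|m|^{-q(d+1)}$, sum over $m$, and apply the Borel--Cantelli lemma. Since each of these polynomials has finitely many zeros, $\theta(z)gv$ satisfies \eqref{eq:dioph} for almost every $z$, with $\beta=d-1+q(d+1)$. Integrating over $g$ finishes the proof.
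\end{proof}

\subsubsection{Magnification erases translations along the slices}
Let $\mu_\xi$ be the law of $X\bmod\Z^d$ under $\PP_\xi$, so that $T\mu_\xi=\mu_{\sigma\xi}$. Let $\kappa_\xi$ be the standard Gaussian measure on $S_\xi$. Vectors and measures on $\R^d$ are reduced modulo $\Z^d$ when they are combined with points or measures on $\T^d$. Turning conditional measures into translation invariance is a familiar step in measure rigidity \cite{Hos,KS}. The form we need is asymptotic, and requires only one map.

\begin{lemma}\label{invariance}
For almost every $\xi$ and every $v\in S_\xi$,
$$\Delta_j(v):=\big\|T^j(\mu_\xi*\kappa_\xi*\delta_v)-T^j(\mu_\xi*\kappa_\xi)\big\|\longrightarrow0 .$$
\end{lemma}
\begin{proof}
For $v\in S_\xi$ we have $\|\kappa_\xi*\delta_v-\kappa_\xi\|\le|v|$, so $\Delta_j(v)\le|v|$. Each $\Delta_j$ is also even and subadditive. Hence the vectors with $\Delta_j(v)\to0$ form a closed subgroup of $S_\xi$. By Lemma \ref{direction} it is enough to treat $v\in\supp\rho_\xi$.

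Fix $\epsilon>0$, and condition $\mathbb J$ on $\xi$ and on the event $|w-v|<\epsilon$, which has positive probability. Let $\nu$ and $\nu'$ be the resulting laws of $X(\omega)$ and $X(\omega')$ modulo $\Z^d$. Since $X(\omega')=X(\omega)+w$ and $w-v\in S_\xi$,
\begin{equation}\label{eq:close}
\|\nu*\kappa_\xi*\delta_v-\nu'*\kappa_\xi\|\le\epsilon .
\end{equation}
The conditioned law of $\omega$ is $f\,\PP_\xi$ for some probability density $f$. As $A^jX\bmod\Z^d$ is $\mathcal A_j$-measurable, \eqref{eq:tail} gives
$$\|T^j\nu-T^j\mu_\xi\|\le\|\E_\xi(f\mid\mathcal A_j)-1\|_{L^1(\PP_\xi)}\longrightarrow0.$$
The same holds for $\nu'$. Now apply the homomorphism $T^j$ to \eqref{eq:close}. Push-forwards and convolutions with probability measures do not increase total variation, so $\limsup_j\Delta_j(v)\le\epsilon$.
\end{proof}

For given $\xi$, let $x\sim\mu_\xi$, $g\sim\kappa_\xi$ and $v\sim A\kappa_{\sigma^{-1}\xi}$ be independent. Note that $v\in S_\xi$. Define
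$$\iota_j(\xi)=I\big(T^j(x+g+v);\,v\big).$$

\begin{lemma}\label{info}
We have $\int\iota_j(\xi)\,d\xi\to0$ as $j\to\infty$.
\end{lemma}
\begin{proof}
By data processing, $\iota_j\le I(g+v;v)\le\frac d2\log(1+\|A\|^2)$. So it suffices to prove convergence for almost every $\xi$.

Let $Y=x+g+v$, and let $Q$ be the product of the laws of $Y$ and $v$. Let $f$ be the density of the law of $(Y,v)$ with respect to $Q$. Then
$$\iota_j=\int f_j\log f_j\,dQ,\qquad\text{where } f_j=\E_Q(f\mid T^jY,v).$$
Since $\iota_0<\infty$, Jensen's inequality shows that the functions $f_j\log f_j$ are uniformly integrable. Given $v$, the law of $T^jY$ is within $\Delta_j(v)$ of a measure that does not depend on $v$. Hence $\|f_j-1\|_{L^1(Q)}\le2\,\E\Delta_j(v)$, which tends to $0$ by Lemma \ref{invariance}. Therefore $\iota_j\to0$.
\end{proof}

\subsubsection{Proof of Theorem \ref{key}}
We measure entropy at a given resolution by adding Gaussian noise, as in \cite{BV}. Fix $N$. For given $\xi$, take independent random variables
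$$x\sim\mu_\xi,\qquad g_j\sim\kappa_{\sigma^{-j}\xi}\quad(j\ge0),\qquad \zeta\text{ standard Gaussian in }\R^d,$$
and put
$$e_n(\xi)=\Ent\Big(x+A^{-N}\zeta+\sum_{j=0}^nA^jg_j\bmod\Z^d\Big).$$

\noindent\textbf{Lengthening the blur adds little entropy.} Proposition \ref{ent}(1) and the identity $\mu_\xi=T^j\mu_{\sigma^{-j}\xi}$ give
$$e_{j+1}(\xi)-e_j(\xi)\le I\big(x+A^jg_j+A^{j+1}g_{j+1};\,g_{j+1}\big)=\iota_j(\sigma^{-j}\xi).$$
The right hand side does not depend on $N$. So by Lemma \ref{info}, for every fixed integer $R\ge1$,
\begin{equation}\label{eq:little}
\int e_0\,d\xi\ge\int e_{RN}\,d\xi-o(N).
\end{equation}

\noindent\textbf{A long blur fills the torus.} Let $n=RN$ and $L=\|A\|>1$. By Proposition \ref{ent}(1) and (2),
\begin{equation}\label{eq:fourier}
0\ge e_n(\xi)\ge-\log\sum_{m\in\Z^d}\exp\Big(-4\pi^2\big(\Var\langle m,A^{-N}\zeta\rangle+\Var\langle m,A^ng_n\rangle\big)\Big).
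\end{equation}
The first variance is at least $L^{-2N}|m|^2$. In particular $e_n(\xi)\ge-O(N)$, uniformly in $\xi$. Let $v\in S_\xi$ and $c$ be as in Lemma \ref{dioph}. Then $A^{-n}v\in S_{\sigma^{-n}\xi}$, so for $m\ne0$,
$$\Var\langle m,A^ng_n\rangle\ge\frac{\langle m,v\rangle^2}{|A^{-n}v|^2}\ge\frac{c^2|m|^{-2\beta}}{\|A^{-n}\|^{2}}.$$
Choose $R$, depending only on $A$, such that $\|A^{-RN}\|\le L^{-(2\beta+1)N}$ for all $N$. If $0<|m|\le L^{2N}$, then the second variance is at least $c^2L^{2N}$, and there are $O(L^{2dN})$ such $m$. If $|m|>L^{2N}$, then the first variance is at least $|m|$. So the sum in \eqref{eq:fourier} tends to $1$ for almost every $\xi$. By dominated convergence, $\int e_{RN}\,d\xi=-o(N)$. Thus \eqref{eq:little} gives
\begin{equation}\label{eq:full}
\int e_0\,d\xi\ge-o(N).
\end{equation}

\noindent\textbf{Projecting along the slices.} Choose $\xi$ at random, then $X$ according to $\PP_\xi$, and let $Z=X+A^{-N}\zeta+g_0\in\R^d$. By \eqref{eq:full} and Proposition \ref{ent}(3),
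$$\Ent(Z)\ge\Ent(Z\mid\xi)\ge-o(N).$$
The $W_i$-component of $Z$ has bounded variance, so $\Ent(Z)\le\Ent(\Pi_iZ)+O(1)$, where the last entropy is computed in $U_i$. Since $g_0\in W_i$, we have $A^N\Pi_iZ=A^N\Pi_iX+\Pi_i\zeta$. By Proposition \ref{ent}(3) and Lemma \ref{upper},
$$\Ent(\Pi_iZ)=-N\chi_i+\Ent(A^N\Pi_iX+\Pi_i\zeta)\le-N\chi_i+H(\lfloor A^N\Pi_iX\rfloor)+O(1)\le N(h_i-\chi_i)+o(N).$$
Dividing by $N$ and letting $N\to\infty$ gives $h_i\ge\chi_i$. \qed

\section{On the proof of Theorem \ref{main} part (2)}\label{sec:two}
Let $A$ be split. Then each $E_j$ is a rational subspace, so $\Pi_i\Z^d$ is a lattice in $U_i$. The projection $\Pi_i$ induces a factor map
$$p_i:\T^d\to\T_i:=U_i/\Pi_i\Z^d$$
onto an expanding toral endomorphism, which we also denote by $T$. For an invariant measure $\nu$, put $\Phi(\nu)=\sum_ic_i\,h(p_i\nu)$.

\begin{proposition}\label{split}
\begin{enumerate}
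\item Every ergodic measure $\mu$ satisfies $\dim\mu\ge\Phi(\mu)$.
\item If $K$ is compact and invariant and $0<\gamma<\dim_HK$, then some invariant measure $\nu$ on $K$ satisfies $\Phi(\nu)\ge\gamma$.
\end{enumerate}
\end{proposition}

This implies Theorem \ref{main} part (2). Indeed, the factors are expansive, so $\Phi$ is affine and upper semicontinuous. It therefore attains its maximum over the invariant measures on $K$ at an ergodic measure $\mu$, and then $\dim\mu\ge\Phi(\mu)\ge\dim_HK$.

\begin{proof}[Proof of (1)]
Take the digit process (a), and let $y=\Pi_iX\bmod\Pi_i\Z^d$, which has law $p_i\mu$. An expanding toral endomorphism has a finite one-sided generator, so $H(y\mid T^Ny)=Nh(p_i\mu)$. Given $T^Ny$ and $\lfloor A^N\Pi_iX\rfloor$, there are boundedly many possibilities for $y$. Hence $h_i\ge h(p_i\mu)$ by Lemma \ref{upper}, and Theorem \ref{LY} gives the claim.
\end{proof}

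\begin{proof}[Proof of (2)]
By Frostman's lemma there is a probability measure $\mu_0$ on $K$ with $\mu_0(B(x,r))=O(r^\gamma)$. Let $\nu$ be a weak-* limit, along a subsequence, of
$$\nu_R=\Big(\sum_{k=1}^R\frac1k\Big)^{-1}\sum_{k=1}^R\frac1k\,T^k\mu_0 .$$
It is an invariant measure on $K$. Choose finite partitions $\mathcal Q_i$ of $\T_i$ into sets of small diameter $\epsilon$ with $p_i\nu$-null boundaries, and pull them back to $\T^d$. For $t\ge1$ let
$$J_i(t)=\{k\in\Z: t/\lambda_{i+1}\le k<t/\lambda_i\},\qquad \mathcal C_t=\bigvee_{i=1}^s\ \bigvee_{k\in J_i(t)}T^{-k}\mathcal Q_i .$$

The atoms of $\mathcal C_t$ are approximate cubes. To see this, let $x$ and $x+v$ lie in one atom. Since $0\in J_s(t)$, we may take $|v|\le\epsilon$. Every $0\le k<t/\lambda_i$ belongs to $J_j(t)$ for some $j\ge i$, and $\T_i$ is a factor of $\T_j$. So $A^k\Pi_iv$ is within $O(\epsilon)$ of $\Pi_i\Z^d$ for all these $k$. If $\epsilon$ is small enough, induction on $k$ gives $|A^k\Pi_iv|=O(\epsilon)$ for all of them. Thus the $E_i$-component of $v$ has size at most $e^{-t+o(t)}$, for every $i$. It follows that $H(\mu_0,\mathcal C_t)\ge\gamma t-o(t)$.

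Fix $\ell\ge1$. Let $\mathcal Q_i^\ell=\bigvee_{k=0}^{\ell-1}T^{-k}\mathcal Q_i$ and $b_{i,k}=\frac1\ell H(T^k\mu_0,\mathcal Q_i^\ell)$. Cut each $J_i(t)$ into blocks of length $\ell$, use subadditivity of entropy, and average over the $\ell$ ways of cutting. This gives
$$\gamma t-o(t)\le\sum_{i=1}^s\sum_{k\in J_i(t)}b_{i,k}+O(\ell).$$
Integrate this against $dt/t^2$ over $[1,R]$. For $k\ge1$, the set of $t$ with $k\in J_i(t)$ has $dt/t^2$-measure at most $c_i/k$, and only $k=O(R)$ occur. The numbers $b_{i,k}$ are bounded, so by concavity of entropy,
$$\gamma\le\sum_ic_i\,\frac1{\log R}\sum_{k=1}^R\frac{b_{i,k}}k+o(1)\le\sum_i\frac{c_i}\ell H(\nu_R,\mathcal Q_i^\ell)+o(1).$$
Letting $R\to\infty$ along the subsequence, and then $\ell\to\infty$, yields $\gamma\le\Phi(\nu)$.
\end{proof}

\section{On the proof of Theorem \ref{main} part (3)}\label{sec:three}
\subsection{Slowly alternating digit sets}
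By a \emph{system} we mean a totally irreducible expanding endomorphism $C$ of a lattice $\Lambda$, together with two non-empty sets $D_+,D_-\subset\Lambda$, each consisting of elements that are pairwise incongruent modulo $C\Lambda$. For $\tau\in\{+,-\}^{\mathbb N}$ let
$$M(\tau)=\Big\{\sum_{k\ge1}C^{-k}a_k:\ a_k\in D_{\tau_k}\Big\}.$$
In this subsection $\lambda_1,d_1,E_1,\Pi_1$ refer to $C$. The point of the next proposition is that the average is taken inside the minimum.

\begin{proposition}\label{moran}
Given finitely many systems, there is a sequence $\tau$ whose runs of equal symbols have lengths tending to infinity, such that in each of the systems
$$\dim_HM(\tau)\ge\gamma:=\min\Big\{d_1,\ \frac{\log|D_+|+\log|D_-|}{2\lambda_1}\Big\}.$$
\end{proposition}
\begin{proof}
Let $\tau^{(j)}$ be the periodic sequence that repeats $j$ plus signs followed by $j$ minus signs. Grouping digits into blocks of length $2j$ presents $M(\tau^{(j)})$ as the support of a process of type (b) for the totally irreducible map $C^{2j}$, with $|D_+|^j|D_-|^j$ digits. Theorems \ref{LY} and \ref{key}, with $i=1$, give $\dim_H\Pi_1M(\tau^{(j)})\ge\gamma$.

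We now extract separated subsystems, as in \cite{PS}. Give $E_1$ a norm in which $C$ multiplies lengths by $e^{\lambda_1}$. Let $b$ bound $|\Pi_1\sum C^{-k}a_k|$ over all sequences of digits from $D_+\cup D_-$. The lower box dimension of $\Pi_1M(\tau^{(j)})$ is at least $\gamma$. So for every large multiple $\ell_j$ of $2j$ there is a set $\mathcal W_j$ of at least $e^{\lambda_1\ell_j(\gamma-1/j)}$ words $a_1\dots a_{\ell_j}$, with $a_k\in D_{\tau^{(j)}_k}$, for which the points
$$\Pi_1\sum_{k\le\ell_j}C^{-k}a_k$$
are $(2b+1)e^{-\lambda_1\ell_j}$-separated. Fix an $\ell_j$ that works for all the given systems.

Let $\tau$ be the concatenation, for $j=1,2,\dots$, of $j\ell_{j+1}$ copies of the block $\tau^{(j)}_1\dots\tau^{(j)}_{\ell_j}$. If $t_n$ is the position at which the $n$-th block ends, then $t_{n+1}/t_n\to1$. In each block choose a word uniformly from the corresponding $\mathcal W_j$, independently of the other blocks. This defines a probability measure on $\Pi_1M(\tau)$. Two choices that differ in the first $n$ blocks give points at distance at least $e^{-\lambda_1t_n}$. So a set of diameter less than $e^{-\lambda_1t_n}$ has measure at most $e^{-\lambda_1t_n(\gamma-o(1))}$. The mass distribution principle gives $\dim_H\Pi_1M(\tau)\ge\gamma$.
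\end{proof}

\subsection{Construction of the invariant set}
Suppose that $A$ is neither totally irreducible nor split.

\medskip\noindent\textbf{Two invariant subspaces.} Choose a power $B$ of $A$ whose characteristic polynomial is reducible, and such that no quotient of two distinct eigenvalues of $B$ is a root of unity. Then $B$ is totally irreducible on each of its rational composition factors. It is not split, since the conjugates of $\alpha^k$ are the $k$-th powers of the conjugates of $\alpha$. So there is a minimal rational $B$-invariant subspace $V_1$ on which the eigenvalues have at least two moduli, and $V_1\ne\R^d$.

Choose a rational invariant subspace $V_2\supsetneq V_1$ such that $B$ is irreducible on $V_2/V_1$, and let $f$ be its characteristic polynomial there. Let $p:V_2\to V_2/V_1$ be the quotient map, and let
$$V'=V_2\cap\ker f(B)^2.$$
By the primary decomposition $p(V')=V_2/V_1$, and all eigenvalues of $B$ on $V'$ are roots of $f$. Put $\Lambda=\Z^d\cap V_1$ and $\Lambda'=p(\Z^d\cap V')$. These are $B$-invariant lattices in $V_1$ and $V_2/V_1$.

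\medskip\noindent\textbf{The digits.} From now on $\lambda_1<\lambda_2$, $d_1$ and $\chi_1$ refer to $B|_{V_1}$, and $e^{\lambda'}$ is the least modulus of a root of $f$. Fix small $\delta,\eta>0$ with
\begin{equation}\label{eq:choice}
\frac\delta{\lambda_2}<\eta<\frac\delta{\lambda_1},\qquad \delta<\min\{\chi_1,\lambda_2\},\qquad 2\eta<1 .
\end{equation}
Let $n$ be large and $C=B^n$. The index of $C\Lambda$ in $\Lambda$ is at least $e^{n(\chi_1+\lambda_2)}$, and that of $C\Lambda'$ in $\Lambda'$ is at least $e^{n\lambda'}$. So we can choose $D_+,D_-\subset\Lambda$ and $D'\subset\Z^d\cap V'$ with
$$|D_\pm|=\big\lceil e^{n(\chi_1\pm\delta)}\big\rceil,\qquad |D'|=|pD'|=\big\lceil e^{2n\eta\lambda'}\big\rceil,$$
such that $(C,\Lambda,D_+,D_-)$ and $(C,\Lambda',\{0\},pD')$ are systems. Let $\tau$ be given by Proposition \ref{moran} for these two systems, and let $M_1\subset V_1$ and $M'\subset V_2/V_1$ be the two sets $M(\tau)$. Then
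$$\dim_HM_1\ge d_1,\qquad\dim_HM'\ge\eta .$$
Define digit sets in $\Z^d$ by $F_+=D_+$ and $F_-=D_-+D'$, and let
$$M=\Big\{\sum_{k\ge1}C^{-k}a_k:\ a_k\in F_{\tau_k}\Big\}.$$
Over each point of $M'$, the fibre of $p|_M$ contains a translate of $M_1$. Eilenberg's inequality \cite[2.10.25]{Fed} states that $\int^*\mathcal H^a(M\cap p^{-1}y)\,d\mathcal H^b(y)$ is at most a constant multiple of $\mathcal H^{a+b}(M)$. It follows that
\begin{equation}\label{eq:big}
\dim_HM\ge\dim_HM_1+\dim_HM'\ge d_1+\eta .
\end{equation}

\medskip\noindent\textbf{The two components.} For a finite set $F$ write $K(F)=\{\sum_{k\ge1} C^{-k}a_k:a_k\in F\}$. Lemma \ref{cover}, applied in $V_1$ with $i=2$, gives
$$\udim K(F_+)\le d_1+\frac{\log|D_+|-n\chi_1}{n\lambda_2}=d_1+\frac\delta{\lambda_2}+o(1)$$
as $n\to\infty$. Also $K(F_-)=K(D_-)+K(D')$. Lemma \ref{cover}, applied with $i=1$ in $V_1$ and in $V'$, gives
$$\udim K(F_-)\le\frac{\log|D_-|}{n\lambda_1}+\frac{\log|D'|}{n\lambda'}=d_1-\frac\delta{\lambda_1}+2\eta+o(1).$$
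By \eqref{eq:choice} we may fix $n$ so large that
\begin{equation}\label{eq:small}
\udim K(F_+)<d_1+\eta\qquad\text{and}\qquad\udim K(F_-)<d_1+\eta .
\end{equation}

\medskip\noindent\textbf{The invariant measures.} Write $C=A^r$. Let $Y$ be the closure of the shift orbit of $\tau$, and let $\Sigma$ be the compact space of triples $(y,a,l)$ with $y\in Y$, $a_k\in F_{y_k}$ for all $k\ge1$, and $0\le l<r$. The map
$$\Psi(y,a,l)=A^l\sum_{k\ge1}C^{-k}a_k\bmod\Z^d$$
is continuous, and it carries the shift on $(y,a)$ to $T^r$. Let $K=\Psi(\Sigma)$, and let $K_0$ be the image of the triples in which $y$ is constant. Both sets are compact and $T$-invariant. The set $K$ contains $M\bmod\Z^d$, while $K_0$ is the union of the sets $A^lK(F_\pm)\bmod\Z^d$. So $\dim_HK_0<\dim_HK$ by \eqref{eq:big} and \eqref{eq:small}.

A $T$-invariant probability measure on $K$ is $T^r$-invariant, so it lifts through $\Psi$ to a shift-invariant measure on $\Sigma$. The runs of $\tau$ have lengths tending to infinity, so every $y\in Y$ changes symbol with frequency zero. By the ergodic theorem, the lifted measure gives full mass to the triples with constant $y$. Hence the original measure is supported on $K_0$. \qed

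\begin{example}\label{ex}
For the matrix \eqref{eq:example} no power is needed. Let $V_1=\R^2\times\{0\}$, on which the eigenvalues are $\beta_1=(11-\sqrt{53})/2\approx1.86$ and $\beta_2=(11+\sqrt{53})/2\approx9.14$. Let $V'$ be the third axis, and take
$$D_+=\{(k,0,0):0\le k\le3\},\qquad D_-=\{0\},\qquad D'=\{0,(0,0,1)\}.$$
The group $\Lambda/A\Lambda$ has order $17$ and is generated by $(1,0,0)$, so the elements of $D_+$ are incongruent. Since $\beta_1^2<4$, Proposition \ref{moran} gives $\dim_HM_1\ge1$ and $\dim_HM'\ge\frac12$. Hence $\dim_HK\ge\frac32$. On the other hand $K(F_-)$ is a segment, and
$$\udim K(F_+)\le1+\frac{\log(4/\beta_1)}{\log\beta_2}<1.35 .$$
\end{example}

\end{document}
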